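\documentclass[11pt]{amsart}
\usepackage{amssymb, enumerate}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\pp}{\mathfrak{p}}

\begin{document}
\title{Extreme class numbers of number fields of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under GRH, we determine the maximal order of the class number among all number fields of all degrees. We show that $h_K\ll \sqrt{D_K}\log\log D_K$ with an absolute constant, so that Littlewood's order of magnitude for imaginary quadratic fields is never exceeded. We also determine the maximal order among non-CM fields and among totally real fields. The main step is an upper bound for the residue of the Dedekind zeta function in terms of the regulator.
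\end{abstract}

\maketitle

\section{Introduction}

For an imaginary quadratic field $K$ with class number $h_K$ and absolute discriminant $D_K$, Littlewood \cite{Lit} proved under GRH that
\begin{equation}\label{Littlewood}
h_K\ll \sqrt{D_K}\log\log D_K,
\end{equation}
and that this order is attained. For real quadratic fields, the regulator lowers the bound by a factor $\log D_K$, and Montgomery and Weinberger \cite{MW} showed that the result is again sharp.

Now let $K$ be a number field of degree $n$ and signature $(r_1,r_2)$, with regulator $R_K$ and $w_K$ roots of unity. Put $\kappa_K=\operatorname{Res}_{s=1}\zeta_K(s)$. The class number formula reads
\begin{equation}\label{cnf}
h_K=\sqrt{D_K}\,\frac{\kappa_K}{\Delta_K},\qquad\text{where}\quad \Delta_K=2^{r_1}(2\pi)^{r_2}\frac{R_K}{w_K}.
\end{equation}
When $n$ is fixed, GRH gives $\kappa_K\ll_n(\log\log D_K)^{n-1}$; see \cite{CK, GGLM}. Fields of fixed degree with extreme residues or class numbers were constructed by Duke \cite{Duke}, by Cho and Kim \cite{CK}, and by Lemke Oliver, Thorner and Zaman \cite{LTZ}.

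When $n$ grows, the residue can be a power of the discriminant. Tsfasman and Vl\u{a}du\c{t} \cite[Theorems G and K]{TV} found a tower in which $\kappa_K>D_K^{0.05}$ and $h_KR_K>D_K^{0.53}$, and they proved under GRH that $h_KR_K\ll D_K^{0.547}$ for all number fields. Their bound for $h_K$ alone \cite[Proposition 7.1]{TV} still exceeds $\sqrt{D_K}$ by a power of $D_K$, for instance in a totally complex tower of bounded root discriminant where the primes up to $11$ split completely. To our knowledge, even the bound $h_K\leq D_K^{1/2+o(1)}$ has not been obtained uniformly in the degree, with or without GRH.

We show that (\ref{Littlewood}) holds for every number field. Throughout, GRH means the Riemann hypothesis for Dedekind zeta functions. Proofs of it have recently been announced (see \cite{Liu} and the references there), but we keep it as a hypothesis. Imaginary quadratic fields are counted as CM fields. From here on, \emph{all implied constants are absolute}.

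\begin{Thm}\label{main}
Assume GRH, and let $K\neq\Q$ be a number field of any degree.
\begin{enumerate}
\item We have $h_K\ll\sqrt{D_K}\log\log D_K$.
\item If $K$ is not a CM field, then $h_K\ll\sqrt{D_K}\,\dfrac{(\log\log D_K)^3}{\log D_K}$.
\item If $K$ is totally real, or is a non-CM field of unit rank at least $2$, then $h_K\ll\sqrt{D_K}\,\dfrac{\log\log D_K}{\log D_K}$.
\end{enumerate}
Each of the three bounds is attained, up to a constant, by infinitely many fields.
\end{Thm}

We do not determine the best constants. For quadratic fields this is already the open problem of removing the factor $2$ from Littlewood's bound. Theorem \ref{main} comes from the following inequality, which says that a large residue forces an even larger regulator.

\begin{Thm}\label{residue}
Assume GRH. There is an absolute constant $\theta>0$ such that
$$
\kappa_K\ll\begin{cases}\Delta_K^{1-\theta}, &\text{if $K$ is not a CM field},\\ \Delta_K^{1-\theta}\log\log D_K, &\text{if $K$ is a CM field}.\end{cases}
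$$
\end{Thm}

It also tells us where the extreme class numbers are.

\begin{Cor}\label{structure}
Assume GRH. Then $h_K\ll e^{-\theta n}\sqrt{D_K}\log\log D_K$ for all $K\neq \Q$. For each $\delta>0$, all but finitely many of the fields with $h_K\geq\delta\sqrt{D_K}\log\log D_K$ are CM fields, and their maximal real subfields lie in a finite set.
\end{Cor}

The main difficulty is with fields of large degree and bounded root discriminant. There the regulator bounds of Zimmert \cite{Zi} and Friedman \cite{Fr} do not see the small primes which make $\kappa_K$ large, and those of Remak \cite{Rem} and Silverman \cite{Sil} are vacuous. We use two unconditional substitutes. In Section \ref{local}, we show that small primes force a large regulator. This combines the congruence argument of Bombieri and Zannier \cite{BZ} with an average over pairs, as in the packing bounds of Blichfeldt and Plotkin. In Section \ref{subfield}, we show that a small regulator forces a large subfield of small root discriminant. This is modelled on Castelnuovo's bound for the genus of a curve, and it uses the reverse Minkowski method of Regev and Stephens-Davidowitz \cite{RS}. The first estimate is enough when $R_K^{1/n}$ is small, and the second when it is large. The two ranges overlap only narrowly, so we keep track of numerical constants.

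\section{Counting units with local conditions}\label{local}

Put $m=r_1+r_2$ and $r=m-1$. For a unit $\epsilon$, let $\ell(\epsilon)=(n_v\log|\epsilon|_v)_v\in\R^m$, where $n_v=1$ at a real place and $n_v=2$ at a complex place. These vectors form a lattice in the hyperplane $\sum_v\xi_v=0$, of covolume $R_K$ for the measure $d\xi_1\cdots d\xi_r$. We have $w_K\leq 2n^2$, and Friedman \cite{Fr} proved that
\begin{equation}\label{Friedman}
R_K/w_K\geq 0.0031\exp(0.241n+0.497r_1).\qquad\text{Hence } \Delta_K\gg e^{1.15n}.
\end{equation}
When $r\geq1$, we measure the regulator by the number $U=U_K>0$ defined by
\begin{equation}\label{U}
\frac{R_K}{w_K}=\frac{(nU/e)^r}{r!}.
\end{equation}

Write $-\zeta_K'/\zeta_K(s)=\sum_{k\geq2}\Lambda_K(k)k^{-s}$, and put
$$
\psi_K(x)=\sum_{k\leq x}\Lambda_K(k),\quad M_K(x)=\sum_{k\leq x}\frac{\Lambda_K(k)}k,\quad P_K(x)=\exp\Big(\sum_{k\leq x}\frac{\Lambda_K(k)}{k\log k}\Big).
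$$
If $F\subset K$ and $g\geq0$ is non-increasing, then
\begin{equation}\label{compare}
\sum_k\Lambda_K(k)g(k)\leq [K:F]\sum_k\Lambda_F(k)g(k).
\end{equation}
Indeed, a prime of residue degree $f$ over a prime $\pp$ of $F$ contributes at most $f$ times as much as $\pp$.

\begin{Prop}\label{Plotkin}
Fix $x\geq2$ and $\eta>0$. As $n\to\infty$, uniformly in $K$,
$$
\frac{M_K(x)}n\leq\log2+e^{2\eta-2}U_K+o(1).
$$
\end{Prop}

\begin{proof}
Let $s=e^{2\eta-2}nU/m$, and consider the logistic distribution, with distribution function $H(u)=(1+e^{-u/s})^{-1}$. It has mean $0$ and entropy $2+\log s$, and the maximum of two independent samples has mean $s$. Let $f$ be the density on $\R^m$ of $m$ independent samples, and put
$$
\Pi(\xi)=\sum_{\epsilon\in\OO_K^\times}f(\xi+\ell(\epsilon)).
$$
Choose $\xi$ at random with density $f$. Given $\xi$, choose two units $\epsilon,\epsilon'$ independently, giving each unit $\alpha$ the probability $f(\xi+\ell(\alpha))/\Pi(\xi)$. Since $\Pi$ is periodic, both $z=\xi+\ell(\epsilon)$ and $z'=\xi+\ell(\epsilon')$ have density $f$.

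First, we show that $\Pr(\epsilon=\epsilon')=\int f^2/\Pi$ is $o(1)$. By the law of large numbers, with probability $1-o(1)$ the point $z$ lies in the slab $|\sum_v z_v|\leq ms$ and satisfies $f(z)\leq(e^{2-\eta}s)^{-m}$. We have $f/\Pi\leq1$, and by unfolding, the integral of $f/\Pi$ over the slab is $2msR_K/w_K$. As $R_K/w_K\leq(nU/r)^r$,
$$
\Pr(\epsilon=\epsilon')\leq o(1)+(e^{2-\eta}s)^{-m}\cdot 2ms\Big(\frac{nU}r\Big)^r\leq o(1)+2e^{2\eta-1}me^{-\eta m}=o(1).
$$

Next, $z$ and $z'$ are independent and identically distributed once $\xi$ is given. By Cauchy's inequality, $\Pr(\max(z_v,z_v')\leq u)\geq H(u)^2$, and so $\E\max(z_v,z_v')\leq s$. Since $\E\,\xi_v=0$,
\begin{equation}\label{max}
\E\sum_v\max(\ell_v(\epsilon),\ell_v(\epsilon'))\leq ms.
\end{equation}

Finally, let $Y$ be the sum of $\log\Nm\pp$ over the prime powers $\pp^k$ of norm at most $x$ for which $\epsilon\equiv\epsilon'\pmod{\pp^k}$. By Cauchy's inequality again, this congruence has probability at least $1/\Nm\pp^k$. Hence $\E Y\geq M_K(x)$. If $\epsilon\neq\epsilon'$, then
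$$
Y\leq\log|\Nm(\epsilon-\epsilon')|\leq n\log2+\sum_v\max(\ell_v(\epsilon),\ell_v(\epsilon')).
$$
If $\epsilon=\epsilon'$, the right side is non-negative and $Y=\psi_K(x)\leq n\psi_\Q(x)$. Taking expectations and using (\ref{max}), we get $M_K(x)\leq n\log2+ms+o(n)$.
\end{proof}

\section{Subfields generated by small units}\label{subfield}

In this section we prove

\begin{Prop}\label{Castelnuovo}
Let $n\geq100$ and $U=U_K$. Then $K$ has a subfield $F$, of degree $N$, such that
$$
N\geq\frac r{\log(18U+18)}\qquad\text{and}\qquad\frac{\log D_F}N\leq9(U+2)^2.
$$
\end{Prop}

Hadamard's inequality would give an additional term $\log N$ in the second bound, which we cannot afford. To avoid it, we need a reverse Minkowski inequality with an explicit constant. We obtain one by inserting an argument of Klartag \cite{Kl} into the method of \cite{RS}. See \cite{LRR} for recent progress on such inequalities.

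\begin{Lem}\label{reverse}
Let $L$ be a Euclidean lattice of rank $n$, all of whose non-zero sublattices have covolume at least $1$. Then $\rho(L):=\sum_{x\in L}e^{-\pi\|x\|^2}\leq e^{2n}$.
\end{Lem}

\begin{proof}
Such a lattice is called stable if its own covolume is $1$. Put $\mathcal G(S)=\int_Se^{-\pi\|x\|^2}dx$ and $g(L)=\mathcal G(\mathcal V_L)$, where $\mathcal V_L$ is the Voronoi cell. We use the following facts from \cite[Sections 2--4]{RS}.
\begin{enumerate}[(a)]
\item $L$ has a filtration whose successive quotients are stable lattices dilated by factors $\geq1$, and $\rho(L)\leq\rho(L')\rho(L/L')$ for every primitive sublattice $L'$.
\item $\rho(L)g(L)\leq1$.
\item The stable lattices form a compact subset of the lattices of covolume $1$, and $g$ is continuous. A lattice $L$ on the boundary of this set has a sublattice $L'$ of rank strictly between $0$ and $n$ such that $L'$ and $L/L'$ are stable, and $g(L)\geq g(L')g(L/L')$.
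\item If $L$ is a local minimum of $g$ among the lattices of covolume $1$, then $g(L)\geq\mathcal G(T\mathcal V_L)$ for all $T\in SL_n(\R)$.
\end{enumerate}
By (a) and (b), it is enough to show that the minimum of $g$ on the stable lattices is at least $e^{-2n}$. If it is attained on the boundary, this follows from (c) by induction on $n$. By (d), it remains to show that for every symmetric convex body $Q$ of volume $1$, there is $T\in SL_n(\R)$ with $\mathcal G(TQ)\geq e^{-2n}$.

Let $\varphi(\xi)=\log\int_Qe^{\langle\xi,x\rangle}dx\geq0$. The probability density $p_\xi(x)=e^{\langle\xi,x\rangle-\varphi(\xi)}$ on $Q$ has mean $\nabla\varphi(\xi)$ and covariance matrix $\nabla^2\varphi(\xi)$. Since $\nabla\varphi$ is injective with image in $Q$, we have $\int_{\R^n}\det\nabla^2\varphi\leq1$. By Kuperberg \cite{Ku}, the polar body $Q^\circ$ has volume at least $\pi^n/n!$, so $nQ^\circ$ has volume at least $\pi^n$. Hence there is $\xi\in nQ^\circ$ with $\det\nabla^2\varphi(\xi)\leq\pi^{-n}$. For this $\xi$ we have $p_\xi\leq e^n$. Let $x_0$ be the mean of $p_\xi$, and choose $T$ so that $Tx$ has covariance $\sigma^2I$. Then $\sigma^2\leq1/\pi$. By Anderson's inequality \cite{And} and Jensen's inequality,
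$$
\mathcal G(TQ)\geq\mathcal G(T(Q-x_0))\geq e^{-n}\int_Qe^{-\pi\|T(x-x_0)\|^2}p_\xi(x)\,dx\geq e^{-n-\pi n\sigma^2}\geq e^{-2n}.\qedhere
$$
\end{proof}

Let $t=(t_\sigma)$ be a real vector indexed by the $n$ embeddings of $K$, with $t_{\bar\sigma}=t_\sigma$, and let $\bar t$ be the mean of its entries. Define two norms on $K\otimes\R$ by
$$
|x|_t=\max_\sigma e^{-t_\sigma}|\sigma x|,\qquad\|x\|_t^2=\sum_\sigma e^{-2t_\sigma}|\sigma x|^2.
$$
A non-zero $\alpha\in\OO_K$ has $|\alpha|_t\geq e^{-\bar t}$. By comparing volumes, for every $\Q$-subspace $V\subset K$,
\begin{equation}\label{packing}
\#\{\alpha\in V\cap\OO_K:|\alpha|_t\leq1\}\leq(1+2e^{\bar t})^{\dim V}.
\end{equation}
Let $\deg_tV$ be minus the logarithm of the covolume of $V\cap\OO_K$ for $\|\cdot\|_t$, with $\deg_t0=0$.

\begin{Lem}\label{covolume}
Let $F\subset K$ have degree $N$, and let $E\neq0$ be an $F$-subspace of $K$ with $\deg_tE\geq0$. Then $\log D_F\leq2N\bar t$.
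\end{Lem}

\begin{proof}
Write $E\cap\OO_K=\bigoplus_{i=1}^l\mathfrak a_i\beta_i$, with fractional ideals $\mathfrak a_i$ of $F$. The square of its covolume is
$$
D_F^l\prod_i(\Nm\mathfrak a_i)^2\prod_\tau\det G_\tau,\qquad G_\tau=\Big(\sum_{\sigma|\tau}e^{-2t_\sigma}\sigma\beta_i\,\overline{\sigma\beta_{i'}}\Big)_{i,i'},
$$
where $\tau$ runs over the embeddings of $F$. Fix one embedding $\tau_0$, and a set $I$ of $l$ embeddings above it with $\delta=\det(\sigma\beta_i)_{\sigma\in I,\,i\leq l}\neq0$. Let $\Gamma$ be the Galois group of the normal closure of $K$ in $\mathbb C$. For $g\in\Gamma$, the Cauchy--Binet formula gives $\det G_{g\tau_0}\geq|g\delta|^2\exp(-2\sum_{\sigma\in gI}t_\sigma)$. Taking the geometric mean over $g$,
$$
\prod_\tau(\det G_\tau)^{1/N}\geq|\Nm\delta|^{2/|\Gamma|}e^{-2l\bar t}.
$$
The number $\delta\prod_i\tau_0(a_i)$ is integral whenever $a_i\in\mathfrak a_i$, so $|\Nm\delta|^{1/|\Gamma|}\prod_i(\Nm\mathfrak a_i)^{1/N}\geq1$. Hence the square of the covolume is at least $(D_Fe^{-2N\bar t})^l$.
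\end{proof}

\begin{proof}[Proof of Proposition \ref{Castelnuovo}]
Let $\bar t=U$. A unit satisfies $|\epsilon|_t\leq1$ exactly when $(n_vt_v)_v-\ell(\epsilon)$ lies in the simplex $\{\xi_v\geq0,\ \sum\xi_v=nU\}$, which has volume $(nU)^r/r!$. By (\ref{U}), the average number of such units, as $t$ varies, is $e^r$. Fix $t$ for which the set $A$ of such units has $|A|\geq e^r$. After dividing by one of them and shifting $t$, we may assume that $1\in A$. Let $F=\Q(A)$.

First, we bound $N=[F:\Q]$. For an embedding $\tau$ of $F$, put $t_\tau=\min_{\sigma|\tau}t_\sigma$. For $\alpha\in A$, the $N$ integers $\lfloor t_\tau-\log|\tau\alpha|\rfloor$ are non-negative with sum at most $NU$. There are at most $(e(U+1))^N$ such vectors. If two elements of $A$ give the same vector, all conjugates of their ratio have absolute value at most $e$. By (\ref{packing}),
$$
e^r\leq\big(e(U+1)(1+2e)\big)^N\leq(18U+18)^N.
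$$

Second, we show that $F$ is spanned by short products. Let $W$ be the $\Q$-span of $A$, let $k=\dim W$, and let $W^i$ be the span of the products of $i$ elements of $A$. By (\ref{packing}), $k\geq r/(U+\log3)$. The linear form of Kneser's theorem \cite{HLX} says that $\dim V_1V_2\geq\dim V_1+\dim V_2-\dim S$ for non-zero subspaces $V_1,V_2$ of $K$, where $S$ is the subfield $\{x:xV_1V_2\subset V_1V_2\}$. Suppose $W^{i+1}\neq F$, and let $S$ be its stabilizer. Then $W\not\subset S$, so $\dim WS\geq2\dim S$. Taking $V_1=W^i$ and $V_2=WS$, we get $\dim W^{i+1}\geq\dim W^i+k/2$. Hence $W^J=F$ for $J=\lfloor2n/k\rfloor$. Since $r\geq0.49n$,
\begin{equation}\label{J}
J\leq4.1(U+\log3).
\end{equation}

Third, we find a sublattice of small covolume. Let $b$ be an integer with $2e^U<b\leq3e^U$. Non-zero elements of $b\OO_K$ have $|\cdot|_t>2$, so the elements of $A$ are distinct modulo $b$. Hence the $|A|^6$ sums $\sum_{i=0}^5b^i\alpha_i$, with $\alpha_i\in A$, are distinct. Put $t'_\sigma=t_\sigma+6\log b$. These sums satisfy $|x|_{t'}\leq1/2$, and so $\|x\|_{t'}^2\leq n/4$. For the norm $\|\cdot\|_{t'}$, we obtain
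$$
\rho(\OO_K)\geq e^{6r-\pi n/4}>e^{2n}.
$$
By Lemma \ref{reverse}, some subspace of $K$ has $\deg_{t'}>0$. Let $V$ be a subspace which maximizes $\deg_{t'}$. Then $V\neq0$, and every quotient lattice of $V\cap\OO_K$ has covolume at most $1$.

Finally, put $t''=t'+Jt$ and $E=FV$. Among the subspaces of $E$ which maximize $\deg_{t''}$, let $V'$ be one of the largest dimension. Let $\alpha$ be a product of $J$ elements of $A$. Then $\|\alpha x\|_{t''}\leq\|x\|_{t'}$ for all $x$. Hence the image of $\alpha(V\cap\OO_K)$ in $E/V'$ has covolume at most $1$, and so $\deg_{t''}(V'+\alpha V)\geq\deg_{t''}V'$. This forces $\alpha V\subset V'$. These products span $F$, so $V'=E$ and $\deg_{t''}E\geq0$. By Lemma \ref{covolume} and (\ref{J}),
$$
\frac{\log D_F}N\leq2U+12(U+\log3)+8.2\,U(U+\log3)\leq9(U+2)^2.\qedhere
$$
\end{proof}

\section{Formula for the residue under GRH}

We now express $\kappa_K$ by a short Euler product, whose length is governed by a subfield. Put $\mathcal E_K(x)=(\log D_K+n\log x)/\sqrt x$.

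\begin{Prop}\label{Euler}
Assume GRH. Let $F\subset K$, $j=[K:F]$, and $2\leq x\leq z$. Then
\begin{equation}\label{tail}
\log\frac{P_K(z)}{P_K(x)}\leq j\Big(\log\frac{\log z}{\log x}+O(1+\mathcal E_F(x))\Big).
\end{equation}
If $K\neq\Q$, $j\leq4$ and $\mathcal E_F(x)\ll1$, then
\begin{equation}\label{short}
\kappa_K\ll P_K(x)(\log\log D_K)^{j-1}.
\end{equation}
\end{Prop}

\begin{proof}
By \cite{LO}, $\psi_K(x)=x+O(\mathcal E_K(x)\,x\log x)$ for $x\geq 2$. By Mertens' theorem for $K$, $P_K(x)\sim e^\gamma\kappa_K\log x$ as $x\to\infty$, where $\gamma$ is Euler's constant. Partial summation gives
\begin{equation}\label{Mertens}
\log P_K(x)=\log(e^\gamma\kappa_K\log x)+O(\mathcal E_K(x)).
\end{equation}
Apply (\ref{compare}) with $g(k)=\min\big(\frac1{x\log x},\frac1{k\log k}\big)$ for $k\leq z$, and $g(k)=0$ for $k>z$. We get
$$
\log\frac{P_K(z)}{P_K(x)}\leq j\Big(\frac{\psi_F(x)}{x\log x}+\log\frac{P_F(z)}{P_F(x)}\Big),
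$$
and (\ref{tail}) follows from (\ref{Mertens}) for $F$. For (\ref{short}), take $z=\max(x,\log^2D_K)$. Then $\mathcal E_K(z)\ll1$, so $\kappa_K\ll P_K(z)/\log z\ll P_K(x)(\log z/\log x)^{j-1}$.
\end{proof}

By (\ref{compare}) with $F=\Q$, we have the trivial bound
\begin{equation}\label{trivial}
P_K(x)\leq(C\log x)^n\qquad(x\geq2)
\end{equation}
with $C$ absolute. The next two lemmas improve on it. They are variants of estimates of Tsfasman and Vl\u{a}du\c{t} \cite{TV} and of Ihara \cite{Ih}.

\begin{Lem}\label{MtoP}
If $M_K(x)\leq Bn$, then
$$
P_K(x)^{1/n}\leq\min\Big(e^\gamma(B+1),\ \exp\big(0.185+\tfrac B{\log3}\big)\Big).
$$
\end{Lem}

\begin{proof}
For $y>1$, put
$$
G(y)=\sum_{k\leq y}\frac{\Lambda_\Q(k)}k\Big(\frac1{\log k}-\frac1{\log y}\Big)=\int_1^y\frac{M_\Q(u)}{u\log^2u}\,du.
$$
By (\ref{compare}), $\frac1n\log P_K(x)\leq G(y)+B/\log y$. The second bound follows from $G(3)<0.185$. For an integer $a\geq1$, we have $M_\Q(a)\geq\frac1a\log a!\geq\log(a+1)-1$. Hence $M_\Q(u)\geq\log u-1$ for all $u\geq1$. By Mertens' theorem, $G(y)-\log\log y\to\gamma-1$. Integrating from $y$ to $\infty$, we find $G(y)\leq\log\log y+\gamma-1+1/\log y$. Now take $\log y=B+1$.
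\end{proof}

\begin{Lem}\label{Ihara}
Assume GRH, and fix $x\geq2$ and $\lambda\geq36$. Let $F$ run through a sequence of fields with degree $N\to\infty$ and $\log D_F\leq(\lambda+o(1))N$. Then $M_F(x)\leq(2\log\lambda-1)N$ for large $N$.
\end{Lem}

\begin{proof}
The basic inequality of Tsfasman and Vl\u{a}du\c{t} \cite[GRH Corollary A]{TV}, applied to subsequences, gives $\sum_{k\leq x}\Lambda_F(k)/\sqrt k\leq(\frac12+o(1))\log D_F$. Let $y=\lambda^2/4\geq324$. We have
$$
\frac1k\leq\max\Big(\frac1k-\frac1y,0\Big)+\frac1{\sqrt{ky}},\qquad\sum_{k\leq y}\Lambda_\Q(k)\Big(\frac1k-\frac1y\Big)\leq\frac{\log\lfloor y\rfloor!}y\leq\log y-0.9.
$$
By (\ref{compare}), $M_F(x)/N\leq\log y-0.9+\lambda/(2\sqrt y)+o(1)\leq2\log\lambda-1.2+o(1)$.
\end{proof}

\section{Extreme class numbers}

\subsection{The residue and the regulator}

Put
$$
\Phi(U)=\max\big(e^{1.15},\ \min(2U,\sqrt{4\pi U})\big).
$$
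Let $\mu=m/n\in[\frac12,1]$. If $U=U_K\geq1$ and $n\to\infty$, then by (\ref{U}) and Stirling's formula,
\begin{equation}\label{Stirling}
\frac{\log\Delta_K}n=(2\mu-1)\log2+(1-\mu)\log2\pi+\mu\log\frac U\mu+o(1+\log U).
\end{equation}
The main term is concave in $\mu$, and its values at $\mu=1$ and $\mu=\frac12$ are $\log2U$ and $\log\sqrt{4\pi U}$. Together with (\ref{Friedman}), this gives, for all values of $U_K$,
\begin{equation}\label{Delta}
\Delta_K\geq\Phi(U_K)^{(1-o(1))n}.
\end{equation}
We prove

\begin{Prop}\label{key}
Assume GRH. There is an absolute constant $\theta_0\in(0,1)$ such that, for every $K$ of sufficiently large degree $n$,
$$
P_K(e^{n^3})\leq\Phi(U_K)^{(1-\theta_0)n}.
$$
\end{Prop}

\begin{proof}
If not, there is a sequence of fields with $n\to\infty$ and $P_K(e^{n^3})\geq\Phi(U_K)^{(1-o(1))n}$. We may assume that $U_K$ tends to a limit $u\in[0,\infty]$. Let $F$ be the subfield in Proposition \ref{Castelnuovo}. By (\ref{tail}), for every $x\geq2$,
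\begin{equation}\label{cut}
\frac{\log P_K(e^{n^3})}n\leq\frac{\log P_K(x)}n+O\Big(\frac{\log n\,\log(U_K+2)}n+\frac{U_K^2+\log x}{\sqrt x}\Big).
\end{equation}
(This is trivial if $x>e^{n^3}$.) If $u=\infty$, take $x=U_K^4$. By (\ref{trivial}), the right side is $o(\log U_K)$, which is a contradiction.

Now suppose $u<\infty$, and fix $x$. By Proposition \ref{Plotkin}, and by (\ref{compare}) and Lemma \ref{Ihara} with $\lambda=9(u+2)^2$, we have $M_K(x)\leq(B+o(1))n$, where
$$
B=\min\big(\log2+e^{-2}u,\ 4\log(3u+6)-1\big).
$$
Apply Lemma \ref{MtoP}, and let first $n$ and then $x$ tend to infinity in (\ref{cut}). We obtain
$$
\Phi(u)\leq\min\Big(e^\gamma(B+1),\ \exp\big(0.185+\tfrac B{\log3}\big)\Big).
$$
We check that this is false for every $u$.

If $u\leq2$, then $B<0.97$, and $0.185+B/\log3<1.07<1.15$.

If $2\leq u\leq170$, then $e^\gamma(B+1)\leq0.242u+3.02$. This linear function is less than the concave function $\min(2u,\sqrt{4\pi u})$ at both endpoints, since $3.51<4$ and $44.2<46.2$. Hence it is less on the whole interval.

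If $u\geq170$, then $e^\gamma(B+1)\leq4e^\gamma\log(3u+6)<\sqrt{4\pi u}$. Indeed, $\log(3u+6)/\sqrt u$ is decreasing, and at $u=170$ the last inequality follows from $44.6<46.2$.
\end{proof}

For fields of very large discriminant, a crude form of the inequality of Remak and Silverman is enough. For a unit $\epsilon$, put $|\epsilon|_*=\max_\sigma\big|\log|\sigma\epsilon|\big|$. By Minkowski's second theorem and Dobrowolski's bound \cite{Dob}, if $r\geq1$ there are independent units $\epsilon_1,\dots,\epsilon_r$ with
\begin{equation}\label{minima}
n^{-2}\ll|\epsilon_1|_*\leq\dots\leq|\epsilon_r|_*,\qquad\prod_i|\epsilon_i|_*\leq n^nR_K.
\end{equation}
Suppose that a subfield $F$ is generated by units with $|\epsilon|_*\leq u$. Then it has a $\Q$-basis of monomials of degree less than $n$ in these units, and Hadamard's inequality gives
\begin{equation}\label{Hadamard}
\log D_F\leq n\log n+2n^2u.
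\end{equation}
If $K\neq\Q$ is not a CM field, every proper subfield has smaller unit rank, so $K=\Q(\epsilon_1,\dots,\epsilon_r)$. Hence, for such $K$,
\begin{equation}\label{Remak}
\log D_K\leq n^{O(n)}R_K.
\end{equation}

\begin{proof}[Proof of Theorem \ref{residue}]
Let $\theta=\theta_0/2$. We may assume that $K\neq\Q$. Let $F$ be the maximal real subfield if $K$ is a CM field, and let $F=K$ otherwise. In both cases $R_K\geq R_F/2$. Put $x=\max(e^{n^3},\log^2D_F)$. By (\ref{short}), it is enough to show that $P_K(x)\ll\Delta_K^{1-\theta}$.

If $x=e^{n^3}$, this follows from Proposition \ref{key} and (\ref{Delta}) for large $n$, and from (\ref{trivial}) and (\ref{Friedman}) for bounded $n$. Otherwise $n^3\leq2\log\log D_F$. Then (\ref{trivial}), and (\ref{Remak}) for $F$, give
\begin{equation}\label{huge}
P_K(x)\ll(\log D_F)^{1/8},\qquad R_F\gg n^2(\log D_F)^{1/2}.
\end{equation}
Hence $P_K(x)\ll\Delta_K^{1/4}\ll\Delta_K^{1-\theta}$.
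\end{proof}

\subsection{True upper bounds}

By (\ref{cnf}) and (\ref{Friedman}), Theorem \ref{residue} implies Theorem \ref{main} (1) and the first assertion of Corollary \ref{structure}. It also shows that if $h_K\geq\delta\sqrt{D_K}\log\log D_K$, then $\Delta_K$ is bounded in terms of $\delta$. In that case $n$ is bounded by (\ref{Friedman}), and the discriminant of the field $F$ in the last proof is bounded by (\ref{Remak}). This proves Corollary \ref{structure}.

We turn to parts (2) and (3) of Theorem \ref{main}. Let $K$ be a non-CM field, and put $\LL=\log D_K$, which we may assume to be large. We will show that
\begin{equation}\label{goal}
\frac{\kappa_K}{\Delta_K}\ll\frac{(\log\LL)^a}{\LL},\qquad\text{where}\quad a=\begin{cases}n-1,&\text{if $r=1$},\\1,&\text{if $r\geq2$}.\end{cases}
\end{equation}
Since $r=1$ implies $n\leq4$, this gives both parts.

If $\Delta_K\geq\LL^{1/\theta}$, then (\ref{goal}) follows from Theorem \ref{residue}. So assume that $\Delta_K<\LL^{1/\theta}$. Then $n\ll\log\LL$ by (\ref{Friedman}). Let $F$ be the field generated by those $\epsilon_i$ in (\ref{minima}) with $|\epsilon_i|_*\leq\LL^{1/2}$, and let $d'$ be the number of the other $\epsilon_i$. By (\ref{Hadamard}), $F\neq K$. Let $j=[K:F]$, and let $d$ be the difference of the unit ranks of $K$ and $F$. By (\ref{minima}), $\LL^{d'/2}\leq n^{O(n)}\LL^{1/\theta}$. Hence
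$$
1\leq d\leq d'\ll\log n.
$$
If $j\geq3$, there are at least two places of $K$ above each archimedean place of $F$. So
\begin{equation}\label{index}
j\geq3\quad\text{implies}\quad d\geq m/2\geq n/4.
\end{equation}

First, suppose that $n$ is bounded. Then $|\epsilon_r|_*\gg\LL$ by (\ref{Hadamard}). If $d'\geq2$, then $R_K\gg\LL^{3/2}$, while $\kappa_K\ll(\log\LL)^n$ by (\ref{Mertens}) and (\ref{trivial}). This is more than enough. If $d'=1$, then (\ref{minima}) and (\ref{Hadamard}) give $R_K\gg\LL(2+\log D_F)$. By (\ref{index}), either $j=2$ or $r=1$, so $j-1\leq a$. Now (\ref{goal}) follows from (\ref{short}) and (\ref{trivial}) with $x=(2+\log D_F)^2$.

Next, suppose that $n$ is large. Then $j=2$ by (\ref{index}). Let $N=n/2$, and let $\iota$ be the non-trivial automorphism of $K/F$. Exactly $d$ archimedean places of $F$ split in $K$. The others, at least $N-2d$ in number, are real places which become complex. We claim that
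\begin{equation}\label{relative}
\Delta_K\geq n^{-O(1)}Z\LL,\qquad\text{where}\quad Z=(4\pi)^NR_F.
\end{equation}

Give $\R^m$ its Euclidean norm. The lattice $\ell(\OO_K^\times)$ then has covolume $\sqrt m\,R_K$, and $\iota$ acts on it as an isometry. The covolume is the product of the covolumes of the $\iota$-fixed sublattice and of the projection to the $(-1)$-eigenspace. The fixed sublattice comes from the units for which $\epsilon/\iota\epsilon$ is a root of unity, so it contains $\ell(\OO_F^\times)$ with index at most $w_K$. Passing from $F$ to $K$ doubles the logarithm at each non-split place. Hence the fixed sublattice has covolume at least $2^{N-2d-1}R_F/w_K$.

The non-zero vectors of the projection have the form $\frac12\ell(\beta)$, where $\beta=\epsilon/\iota\epsilon$ is not a root of unity. Then $K=F(\beta)$, and (\ref{Hadamard}) gives $|\beta|_*\geq\LL/(3n^2)$. So the projection, which has rank $d$, has covolume at least $(\LL/(6n^2\sqrt d))^d\geq\LL/(6n^3)$. Since $r_2\geq N-2d$ and $d\ll\log n$, we obtain (\ref{relative}).

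Now put $x=\max(e^{N^3},\log^2D_F)$. By (\ref{short}) and (\ref{compare}), $\kappa_K\ll P_F(x)^2\log\LL$. The field $F$ has only $O(\log N)$ complex places. Hence $U_F\geq2$ for large $N$ by (\ref{Friedman}), and
$$
\Phi(U_F)^{2N}\leq(4\pi U_F)^N=Z^{1+o(1)}.
$$
If $x=e^{N^3}$, Proposition \ref{key} for $F$ gives $P_F(x)^2\leq Z^{1-\theta}$. Otherwise, since $F$ is not a CM field, (\ref{huge}) applies with $F$ in place of $K$, and gives $P_F(x)^2\ll R_F^{1/2}\ll Z^{1-\theta}$. In either case,
$$
\frac{\kappa_K}{\Delta_K}\ll n^{O(1)}Z^{-\theta}\,\frac{\log\LL}{\LL}\ll\frac{\log\LL}{\LL}.
$$
This proves (\ref{goal}).

\subsection{Number fields attaining the bounds}

By \cite[Theorem 2.1]{LTZ}, for each fixed signature with $n\geq2$ there are infinitely many fields whose class number has the order of magnitude
$$
\sqrt{D_K}\,\frac{(\log\log D_K)^{n-1}}{(\log D_K)^{r_1+r_2-1}}.
$$
The signatures $(0,1)$, $(0,2)$ and $(2,0)$ give the orders in parts (1), (2) and (3) of Theorem \ref{main}. The quartic fields constructed there have Galois group $S_4$, so they are not CM fields. This completes the proof of Theorem \ref{main}.

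\end{document}
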